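\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\acts}{\curvearrowright}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}

\title[The $f$-invariant and Shannon orbit equivalence]{The $f$-invariant of free group actions under orbit equivalence without moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Bowen's $f$-invariant of a free action of a finitely generated free group is preserved by Shannon orbit equivalence, that is, by any orbit equivalence whose cocycles have finite entropy. No bound or moment condition on the length of the cocycles is needed. In particular, two Bernoulli shifts over such a group are Shannon orbit equivalent if and only if they are conjugate.
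\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Kolmogorov, Sinai and Ornstein, Bernoulli shifts over $\mathbb{Z}$ are classified up to conjugacy by their \emph{entropy}. By Dye's theorem, entropy is lost completely if one remembers only the partition of the space into orbits. It is natural to ask how complicated an orbit equivalence has to be in order to change the entropy.

Suppose that two countable groups $\Gamma$ and $\Lambda$ act freely on a standard probability space $(X,\mu)$, preserving the measure and with the same orbits. The equations
$$gx=u(g,x)x,\qquad hx=u'(h,x)x\qquad (g\in\Gamma,\ h\in\Lambda)$$
define two \emph{cocycles} $u:\Gamma\times X\to\Lambda$ and $u':\Lambda\times X\to\Gamma$. For finitely generated groups, the orbit equivalence is \emph{bounded}, respectively \emph{integrable}, if each random variable $u(g,\cdot)$ and $u'(h,\cdot)$ has bounded, respectively integrable, word length. It is \emph{Shannon} if each of them has finite entropy. Integrable orbit equivalences are Shannon \cite[Lemma 2.1]{Austin}. In the other direction, finite entropy puts no restriction on the tail of the word length.

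Austin \cite{Austin} proved that integrable orbit equivalence preserves entropy for finitely generated amenable groups, and asked what happens for nonamenable ones. Kerr and Li introduced Shannon orbit equivalence. They showed that it preserves the maximum sofic entropy for groups with a w-normal amenable subgroup which is neither locally finite nor virtually cyclic \cite{KL21}, and they later treated $\mathbb{Z}$ and the other finitely generated virtually abelian groups \cite{KL24}. The method of \cite{KL21} requires sparse connected subgraphs of the orbits, and it is shown there that it fails for free groups.

Nonabelian free groups are also the basic case in which the question cannot be bypassed by superrigidity, since all nontrivial Bernoulli shifts over such a group are orbit equivalent \cite{Bowen-OE}. Up to conjugacy, these shifts are distinguished by Bowen's \emph{$f$-invariant} \cite{Bowen-f}, which is defined for actions with a generating partition of finite entropy and equals the Kolmogorov--Sinai entropy in rank one. Bowen asked whether the $f$-invariant, among other entropies, is preserved by integrable orbit equivalence \cite[Section 4.6.3]{Bowen-survey}. Bowen and Lin \cite{Bowen-Lin} proved that it is preserved by bounded orbit equivalence.

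We prove invariance under the Shannon condition alone.

\begin{theorem}\label{T:intro}
Let $\Gamma\acts(X,\mu)$ and $\Lambda\acts(X',\mu')$ be Shannon orbit equivalent, free, measure-preserving actions of finitely generated free groups. If one of them has a generating partition of finite entropy, then so does the other, and
$$f(\Gamma\acts X)=f(\Lambda\acts X').$$
\end{theorem}

The actions need not be ergodic, and the value $-\infty$ is allowed. If only one cocycle has finite entropy, we still obtain an inequality (Theorem \ref{T:main}).

\begin{corollary}\label{C:Bernoulli}
For two nontrivial Bernoulli shifts over a finitely generated free group, the following are equivalent: they are Shannon orbit equivalent; their bases have the same entropy in $(0,\infty]$; they are conjugate.
\end{corollary}

By \cite{Bowen-OE}, both statements fail if the hypothesis on the cocycles is removed. The choice of invariant also matters. An elementary example shows that, over the free group of rank two, neither Rokhlin entropy nor maximum sofic entropy is preserved even by bounded orbit equivalence (Proposition \ref{P:example}).

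Our strategy comes from a different subject. To identify Poisson boundaries without moment conditions, Chawla, Forghani, Frisch and Tiozzo \cite{CFFT-hyp, CFFT} use what they call a \emph{pin-down} argument. They truncate the steps of a random walk at a length $L$ and record the rare bad steps in full, which is cheap because the entropy is finite. In \cite{CFFT}, the position of the walk is then reconstructed from data attached to certain \emph{critical times}, whose abundance follows from a soft argument. The essential point is that the entropy rate of these data does not grow with $L$.

We truncate the cocycle $u$ in the same way. Each orbit of $\Gamma$ then spans a subtree of a free group. Some vertices of this subtree come from the orbit, and we call them \emph{critical}. The others lie along the words $u(s,x)$, and without a first moment their mass tends to infinity with $L$. We construct a partition $\theta$ such that:
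\begin{enumerate}
\item $\theta$ looks only at critical vertices, and its entropy can be estimated with an error that does not grow with $L$;
\item the translates of $\theta$ pin down the subtrees completely.
\end{enumerate}

In \cite{CFFT}, the uniformity in $L$ comes from the polynomial growth of flats, which has no counterpart here. If one describes the subtree directly, each of its exceptional branch points may cost about $\log L$, and a logarithmic moment reappears. The new ingredient is to superimpose many independent subtrees, according to a Poisson process of small but fixed intensity $\varepsilon$. This produces a probability measure-preserving action, and we compute its $f$-invariant with two different generating partitions. The first is built from $\theta$ and gives an upper bound in terms of $\Lambda$. The second sees the whole subtrees and gives a lower bound in terms of $\Gamma$. We let $L\to\infty$ first, and only then $\varepsilon\to0$.

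The lower bound is obtained by counting finite models, as in \cite{Bowen-models, Bowen-Lin}. It also uses Stallings folds \cite{Stallings}, which Gaboriau \cite{Gaboriau} applied to orbit equivalence in his computation of the cost of treeings. Poisson suspensions were used to study the entropy of infinite measure-preserving transformations in \cite{JMRR}.

\section{Cocycles and induced actions}

All actions preserve the measure, and invariant null sets are discarded without comment. All free groups are nontrivial and come with a finite basis. We write $B_\rho$ for the ball of radius $\rho$ about the identity, in the group which is clear from the context. We regard a free group as a tree, with an edge labelled $t$ from $h$ to $th$ for each element $t$ of the basis. Right translations are automorphisms of this tree.

Throughout, $\Gamma$ has basis $S$ and rank $r$, and it acts freely on $(X,\mu)$. We denote by $\Delta$ another free group, with basis $T$ and rank $q$.

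\subsection{The induced action}

A \emph{cocycle} is a measurable map $c:\Gamma\times X\to\Delta$ such that $c(g'g,x)=c(g',gx)c(g,x)$. Since $\Gamma$ is free, the maps $c(s,\cdot)$ for $s\in S$ may be prescribed arbitrarily.

\begin{definition}
A cocycle $c$ is \emph{injective} if $c(g,x)\neq1$ whenever $g\ne1$. It is \emph{$L$-bounded} if $c(s,x)\in B_L$ for all $s\in S$ and $x\in X$. A partition of $X$ \emph{reads} $c$ if $c(s,\cdot)$ is constant on each of its atoms, for every $s\in S\cup S^{-1}$.
\end{definition}

Let $c$ be injective, and let $\Gamma$ act on $X\times\Delta$ by $g(x,h)=(gx,h\,c(g,x)^{-1})$. Every orbit meets each set $X\times\{h\}$ at most once, so there is a measurable fundamental domain. The product of $\mu$ and counting measure therefore descends to a $\sigma$-finite, nonatomic measure $m$ on
$$Y:=(X\times\Delta)/\Gamma.$$
Left multiplication on the second coordinate gives the \emph{induced action} of $\Delta$ on $(Y,m)$, also known as the Mackey range. We always write it with a dot. We identify $X$ with the image of $X\times\{1\}$. Then $m|_X=\mu$ and $Y=\Delta\cdot X$, and for $x\in X$ we have
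\begin{equation}\label{E:returns}
\{h\in\Delta : h\cdot x\in X\}=c(\Gamma,x),\qquad c(g,x)\cdot x=gx.
\end{equation}

\begin{lemma}\label{L:subtree}
The action of $\Delta$ on $Y$ is free. If $c$ is $L$-bounded, then for every $y\in Y$ the set $\{h : h\cdot y\in B_L\cdot X\}$ is a subtree of $\Delta$.
\end{lemma}

\begin{proof}
It is enough to consider $y=x\in X$. Freeness follows from \eqref{E:returns} and the freeness of $\Gamma\acts X$. The set in question is the union over $g\in\Gamma$ of the balls $B_Lc(g,x)$. Each ball is connected and contains the centres $c(sg,x)$, $s\in S\cup S^{-1}$, so the union is connected.
\end{proof}

\subsection{Truncating an orbit equivalence}\label{S:truncation}

Suppose that a free group $\Lambda$, with basis $T_0$, acts freely on $X$ with the same orbits as $\Gamma$, and let $u:\Gamma\times X\to\Lambda$ be the associated cocycle. By \cite{Gaboriau}, $\Lambda$ also has rank $r$.

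Introduce a new letter $\bar s$ for each $s\in S$, and let $\Delta\supset\Lambda$ be free on $T:=T_0\sqcup\{\bar s:s\in S\}$. For $L\geq1$ define an $L$-bounded cocycle $c_L:\Gamma\times X\to\Delta$ by
$$c_L(s,x):=\begin{cases}u(s,x)&\text{if }|u(s,x)|\le L,\\ \bar s&\text{otherwise,}\end{cases}\qquad s\in S.$$
A partition which reads $u$ also reads every $c_L$.

\begin{lemma}\label{L:truncation}
The cocycle $c_L$ is injective. For $t\in T_0\cup T_0^{-1}$, let
$$X_t^L:=\{x\in X: t\cdot x\in X\},$$
where the dot refers to the action induced by $c_L$. Then $t\cdot x=tx$ on $X_t^L$, and $\mu(X_t^L)\to1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Extend the action $\Lambda\acts X$ to $\Delta$ by letting $\bar s$ act as $s$. For this action $c_L(g,x)x=gx$, which gives injectivity. If $t\cdot x\in X$, then by \eqref{E:returns} we have $t=c_L(g,x)$ for some $g$, and $t\cdot x=gx=tx$.

Given $x$, choose $g\in\Gamma$ with $u(g,x)=t$. Only finitely many values $u(s,\cdot)$ occur in the expansion of $u(g,x)$. Hence $c_L(g,x)=t$, and so $x\in X_t^L$, for all large $L$.
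\end{proof}

\section{Entropy and the $f$-invariant}

\subsection{The $f$-invariant}

We identify a countable partition with the random variable which sends a point to its atom. We write $H$ for Shannon entropy and $I$ for mutual information. For a finite set $E\subset\Gamma$, let $\beta^E:=\bigvee_{g\in E}g^{-1}\beta$. If $H(\beta)<\infty$, set
\begin{equation}\label{E:F}
F_\Gamma(\beta):=\sum_{s\in S}H(\beta\vee s^{-1}\beta)-(2r-1)H(\beta)=H(\beta)-\sum_{s\in S}I(\beta;s^{-1}\beta)
\end{equation}
and $f_\Gamma(\beta):=\inf_\rho F_\Gamma(\beta^{B_\rho})$. The next two statements hold for all probability measure-preserving actions of finitely generated free groups, whether free or not.

\begin{theorem}[Bowen \cite{Bowen-f, Bowen-Markov}]\label{T:Bowen}
The sequence $F_\Gamma(\beta^{B_\rho})$ is non-increasing in $\rho$. The number $f_\Gamma(\beta)$ is the same for all generating partitions $\beta$ of finite entropy.
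\end{theorem}

This common value is the $f$-invariant $f(\Gamma\acts X)$.

\begin{lemma}\label{L:F}
Let $\beta$ and $\gamma$ have finite entropy. Then
\begin{enumerate}
\item $F_\Gamma(\beta\vee\gamma)\le F_\Gamma(\gamma)+H(\beta|\gamma)$;
\item if $\beta$ is generating, $f(\Gamma\acts X)\le f_\Gamma(\gamma)+H(\beta|\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Mutual information increases under refinement, so (1) follows from \eqref{E:F}. For (2), the partition $\beta\vee\gamma^{B_\rho}$ is generating, so
$$f(\Gamma\acts X)\le F_\Gamma(\beta\vee\gamma^{B_\rho})\le F_\Gamma(\gamma^{B_\rho})+H(\beta|\gamma)$$
for every $\rho$.
\end{proof}

To handle measures which are not normalized, we use the function
$$\varphi(a):=a-a\log a,\qquad \varphi(0):=0.$$
It is increasing on $[0,1]$, and it satisfies
\begin{equation}\label{E:scaling}
\varphi(\varepsilon a)=\varepsilon\varphi(a)+a\,\varepsilon\log\frac1\varepsilon,\qquad\text{hence}\qquad \sum_{P\in\beta}\varphi(\varepsilon\mu(P))=\varphi(\varepsilon)+\varepsilon H(\beta).
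\end{equation}
The following is our form of the uniform integrability lemma of \cite{CFFT-hyp, CFFT}.

\begin{lemma}\label{L:uniform}
If $H(\beta)<\infty$, $0<\varepsilon\le1$ and $\mu(U_L)\to0$, then $\sum_{P\in\beta}\varphi(\varepsilon\mu(P\cap U_L))\to0$.
\end{lemma}

\begin{proof}
Each term tends to zero and is at most $\varphi(\varepsilon\mu(P))$, which is summable.
\end{proof}

\subsection{Finite models}

Let $\gamma:X\to\cA$ be a finite partition. A \emph{model} of size $n$ is a pair $(\sigma,\psi)$, where $\sigma:\Gamma\to\mathrm{Sym}(n)$ is a homomorphism and $\psi$ is a map from $[n]:=\{1,\dots,n\}$ to $\cA$. It is \emph{$(R,\delta)$-accurate} if the law of $(\psi(\sigma(g)v))_{g\in B_R}$, for $v$ uniform in $[n]$, is within $\ell^1$-distance $\delta$ of the law of $(\gamma(gx))_{g\in B_R}$.

\begin{theorem}[Bowen {\cite[Theorem 1.3]{Bowen-models}}]\label{T:models}
For every finite partition $\gamma$,
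$$f_\Gamma(\gamma)=\inf_{R,\delta}\ \limsup_{n\to\infty}\frac1n\log\frac{\#\{(R,\delta)\text{-accurate models of size }n\}}{n!^r}.$$
\end{theorem}

Call a model \emph{$(R,\delta)$-good} if it is $(R,\delta)$-accurate and $g\mapsto\sigma(g)v$ is injective on $B_R$ for all but at most $\delta n$ points $v$.

\begin{corollary}\label{C:models}
Suppose that $f_\Gamma(\gamma)>-\infty$. For $n$ in an infinite set of integers, there are sets $\cM_n$ of $(R_n,\delta_n)$-good models of size $n$, with $R_n\to\infty$ and $\delta_n\to0$, such that
$$|\cM_n|\ge n!^r\exp\big(nf_\Gamma(\gamma)-o(n)\big).$$
\end{corollary}

\begin{proof}
Fix $R$ and $\delta$. Suppose that injectivity fails at more than $\delta n$ points. Since degrees are bounded, the Schreier graph of $\sigma$ then contains $k=\lfloor\delta'n\rfloor$ disjoint cycles of length at most $2R$, where $0<\delta'<1/(4R)$ depends only on $r,R,\delta$.

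For uniformly random $\sigma$, a prescribed set of $i\le n/2$ labelled edges is present with probability at most $(2/n)^i$. There are at most $(2rn)^\ell$ possible cycles of length $\ell$. So the expected number of such families of cycles is at most $C^k/k!$, where $C=\sum_{\ell\le2R}(4r)^\ell$. This decays faster than any exponential in $n$. Hence ``accurate'' can be replaced by ``good'' in Theorem \ref{T:models}, and a diagonal argument gives the claim.
\end{proof}

\subsection{Other notions of entropy}

This subsection is not needed for the main theorem. The \emph{Rokhlin entropy} of an ergodic action is the infimum of the entropies of its generating partitions. It is an upper bound for the sofic entropy with respect to any sofic approximation \cite{Bowen-sofic}.

\begin{proposition}\label{P:example}
The free group of rank two has two boundedly orbit equivalent, free, ergodic actions such that the first has positive sofic entropy for some sofic approximation, and the second has Rokhlin entropy zero.
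\end{proposition}

\begin{proof}
Let $\Gamma=\langle a,b\rangle$ act by the shift on $X=\{0,1,*\}^\Gamma$. To define $\mu$, choose one of the two parity classes of $\Gamma$ with a fair coin, fill it with $*$, and put independent fair bits on the other. This action is free and ergodic. Take a sofic approximation by finite quotients of $\Gamma$ on which parity is defined. On a quotient of size $n$, consider the $2^{n/2}$ labellings with $*$ on the odd elements and bits on the even ones. By the law of large numbers, most of them have local statistics close to $\mu$. So the sofic entropy is at least $\frac12\log2$.

Let $\iota$ be the involution of $X$ which exchanges $x$ and $ax$ whenever $x(1)=1$, and fixes all other points. Put $b':=b\iota$. The transformations $a,b'$ define a second action, with the same orbits and with bounded cocycles. It is free, because contracting the $a$-lines in the two Schreier graphs gives the same tree.

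Let $U:=\{x(1)\ne*\}$, and let $C\subset U$ have positive measure. Let $\mathcal F$ be the smallest $\sigma$-algebra containing $C$ which is invariant under $a$ and $b'$. Since $a^2$ is ergodic on $U$, we have $U=\bigcup_ka^{2k}C\in\mathcal F$. For $x\in U$, we have $x(1)=1$ if and only if $b'x\in U$. So $x(1)$ is $\mathcal F$-measurable. It follows that $\mathcal F$ is invariant under $\iota$, hence under $b$, and therefore contains all measurable sets. As $\mu(C)$ can be arbitrarily small, the second action has Rokhlin entropy zero.
\end{proof}

\section{Entropy of induced actions}

Let $c:\Gamma\times X\to\Delta$ be an injective, $L$-bounded cocycle, with induced action $\Delta\acts(Y,m)$. Given a partition $\beta$ of $X$ with finite entropy, we extend it to $Y$ by giving it a new value $*$ outside $X$. For a finite set $E\subset\Delta$, the \emph{$E$-name} of $y$ is $(\beta(h\cdot y))_{h\in E}$. Set
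$$\Phi_\varepsilon(\beta,E):=\sum_Z\varphi(\varepsilon m(Z)),$$
where $Z$ runs over the level sets of the $E$-name, except the one on which the name is identically $*$. These sets form a partition of $E^{-1}\cdot X$ with finite entropy, so the sum is finite. By analogy with \eqref{E:F}, set
$$\Psi_\varepsilon(\beta,D):=\sum_{t\in T}\Phi_\varepsilon(\beta,B_D\cup B_Dt)-(2q-1)\Phi_\varepsilon(\beta,B_D).$$

\begin{proposition}\label{P:folding}
Let $\beta$ be a generating partition for $\Gamma\acts X$ which has finite entropy and reads $c$. Then for all $D\ge L$ and $0<\varepsilon\le1$,
$$\Psi_\varepsilon(\beta,D)\ge\varepsilon f(\Gamma\acts X)-(r-1)\varphi(\varepsilon).$$
\end{proposition}

\begin{proof}
We will turn each finite model of the action of $\Gamma$ into a finite graph which resembles $B_D\cdot X$, and then count these graphs.

\smallskip\noindent\emph{Step 1: Reductions.}
Choose finite partitions $\gamma_i$ which read $c$ and increase to $\beta$. Each term of $\Psi_\varepsilon(\gamma_i,D)$ converges to the corresponding term of $\Psi_\varepsilon(\beta,D)$. By Lemma \ref{L:F}(2), $\liminf f_\Gamma(\gamma_i)\ge f(\Gamma\acts X)$. So it suffices to prove
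$$\Psi_\varepsilon(\gamma,D)\ge\varepsilon f_\Gamma(\gamma)-(r-1)\varphi(\varepsilon)$$
for every finite partition $\gamma:X\to\cA$ which reads $c$. We may assume $f_\Gamma(\gamma)>-\infty$. Write $c(s,x)=w_s(\gamma(x))$ with $w_s:\cA\to B_L$, and put $B:=B_D\subset\Delta$.

Define the \emph{type} of $y\in Y$ to be
$$z(y):=\{(h,\gamma(x)) : h\in B,\ x\in X,\ h\cdot x=y\}\subset B\times\cA.$$
It carries the same information as the $B$-name of $y$. For $z\neq\emptyset$, and for $(z,z')\ne(\emptyset,\emptyset)$, let
$$p(z):=m\{y:z(y)=z\},\qquad p_t(z,z'):=m\{y:z(y)=z,\ z(t\cdot y)=z'\}.$$
All sums and products over types below have these ranges. Then
$$\Psi_1(\gamma,D)=\sum_{t,z,z'}\varphi(p_t(z,z'))-(2q-1)\sum_z\varphi(p(z)).$$
By \eqref{E:scaling}, $\Psi_\varepsilon(\gamma,D)=\varepsilon\Psi_1(\gamma,D)+\chi\,\varepsilon\log(1/\varepsilon)$, where
$$\chi:=\sum_{t,z,z'}p_t(z,z')-(2q-1)\sum_zp(z)=m(B\cdot X)-\sum_{t\in T}m(B\cdot X\cap t^{-1}B\cdot X).$$
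It is therefore enough to show that
\begin{equation}\label{E:goal}
\chi\ge1-r\qquad\text{and}\qquad\Psi_1(\gamma,D)\ge f_\Gamma(\gamma)+1-r.
\end{equation}

\smallskip\noindent\emph{Step 2: Gluing and folding.}
Let $V$ be a $\Gamma$-set with a labelling $\psi:V\to\cA$, and let $W\subset V$. Regard $V\times B$ as a disjoint union of copies of the tree $B$. For $a=(v,h)$, write $ta=(v,th)$ whenever $th\in B$. We define increasing equivalence relations $\sim_j$ on $V\times B$.
\begin{itemize}
\item The relation $\sim_0$ is generated by the \emph{gluings} $(v,w_s(\psi(v)))\sim(sv,1)$, for $v\in W$ and $s\in S$. Each gluing corresponds to an edge of the Schreier graph of $V$.
\item The relation $\sim_{j+1}$ is generated by $\sim_j$ and the \emph{folds} $ta\sim ta'$, where $a\sim_ja'$, $t\in T\cup T^{-1}$, and both $ta$ and $ta'$ are defined.
\end{itemize}
Let $K_j$ be the quotient graph of $V\times B$ by $\sim_j$, in which edges with the same label, origin and terminus are identified. The \emph{type} of a vertex of $K_j$ is the set of pairs $(h,\psi(v))$ for which $(v,h)$ lies in the corresponding class. A vertex is \emph{defective} if it has two outgoing edges, or two incoming edges, with the same label.

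Consider first $V=W=X$ and $\psi=\gamma$. By \eqref{E:returns}, the map $(x,h)\mapsto h\cdot x$ is constant on the classes of every $\sim_j$. In particular,
\begin{equation}\label{E:distinct}
\text{distinct elements of a class have distinct second coordinates.}
\end{equation}
So classes have at most $|B|$ elements, and the class of any given element stabilizes as $j\to\infty$.

The limit graph $K_\infty$ has no defective vertex, and its part lying over one $\Gamma$-orbit is connected. This part thus immerses in the corresponding $\Delta$-orbit in $Y$, which is a tree by Lemma \ref{L:subtree}. An immersion of a connected graph into a tree is an isomorphism onto a subtree. Hence $K_\infty$ is the subgraph of $Y$ induced on $B\cdot X$, and the two notions of type agree.

\smallskip\noindent\emph{Step 3: Folding a finite model.}
Fix $j$ and put $R:=|B|^{j+1}$. Let $(\sigma,\psi)\in\cM_n$, with $\cM_n$ as in Corollary \ref{C:models}, and take $V=[n]$. Let $W$ consist of those $v$ for which $g\mapsto\sigma(g)v$ is injective on the ball $B_R\subset\Gamma$, and for which there is $x\in X$ with $\psi(\sigma(g)v)=\gamma(gx)$ on this ball.

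We claim that for $i\le j$ the relation $\sim_i$ satisfies \eqref{E:distinct}, and that every relation $a\sim_ia'$ can be derived from a connected set of at most $|B|^{i+1}$ gluing edges, which contains the first coordinates of $a$ and $a'$.

Consider a chain without repetitions made of at most $|B|$ generating pairs of $\sim_i$. By induction on $i$, the chain is derived from a connected set of at most $|B|\cdot|B|^{i}\le R$ gluing edges. This set lies in the $R$-ball about a point of $W$, so the derivation can be copied into $X$. By \eqref{E:distinct} for $X$, the terms of the chain have distinct second coordinates. In particular, no such chain has $|B|+1$ terms. Hence any two equivalent elements are joined by a chain of the kind just considered, and the claim follows. The same bound on derivations holds in $X$.

Consequently, if the $R$-ball about $v$ lies in $W$, the class of $(v,h)$ is computed from the labels on that ball by the same rule as in $X$. This is the case for all but $o(n)$ points $v$.

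We count the vertices and edges of $K_j$ by summing over those of $V\times B$, each weighted by the reciprocal of the number of vertices or edges identified with it. These weights are bounded local functions, and so are the types and the property of being defective. For fixed $j$, the counts divided by $n$ therefore converge, uniformly over $\cM_n$, to the corresponding integrals over $X$. By Step 2 and dominated convergence, these integrals converge as $j\to\infty$ to the corresponding measures in $Y$.

Now let $j=j(n)$ tend to infinity slowly enough, and write $K:=K_{j(n)}$. Let $N$ and $M$ be its numbers of vertices and edges, and put $b:=r(n-|W|)$. The following hold uniformly over $\cM_n$.
\begin{enumerate}
\item[(a)] For $z,z'\ne\emptyset$, the graph $K$ has $np(z)+o(n)$ vertices of type $z$, and $np_t(z,z')+o(n)$ edges labelled $t$ from type $z$ to type $z'$.
\item[(b)] We have $b=o(n)$, and $K$ has $o(n)$ defective vertices. All degrees are at most $2q|B|$.
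\item[(c)] The map $v\mapsto(v,1)$ is a bijection from $[n]$ onto the set of vertices whose type contains a pair with first entry $1$. We call this bijection the \emph{marking}. Every vertex is connected to a marked one.
\item[(d)] $M-N+b\le(r-1)n$.
\end{enumerate}
Only (d) still needs a proof. The graph $V\times B$ has Euler characteristic $n$. Each of the $rn-b$ gluings lowers it by at most one. A fold which identifies two distinct vertices also identifies two distinct edges, so it does not lower it. Hence $N-M\ge n-(rn-b)$. It is important that (d) has no error term, because it will be multiplied by $\log n$.

By (a), $(N-M)/n\to\chi$. So (d) gives the first inequality in \eqref{E:goal}.

\smallskip\noindent\emph{Step 4: Counting.}
Let $d=o(n)$ be the number of edges of $K$ which touch a defective vertex, and let $K'$ be obtained by deleting them. In $K'$, the edges labelled $t$ form a partial injection. Let $N(z)$ be the number of vertices of type $z$, and let $N_t(z,z')$ be the number of $t$-edges of $K'$ from type $z$ to type $z'$. Let $N_t(z,\emptyset)$ and $N_t(\emptyset,z)$ count the vertices of type $z$ with no outgoing, respectively no incoming, $t$-edge in $K'$. By (a) and (b),
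$$N(z)/n\to p(z),\qquad N_t(z,z')/n\to p_t(z,z').$$
These integers, together with $b$ and $d$, take polynomially many values in $n$, so we may regard them as fixed.

Fix a vertex set with $N(z)$ elements of each type $z$. The $t$-edges of $K'$ are specified by sorting the vertices according to the type of their successor, sorting them according to the type of their predecessor, and choosing bijections between the corresponding classes. So they can be chosen in
$$\frac{\prod_zN(z)!^2}{\prod_{z,z'}N_t(z,z')!}$$
ways. The deleted edges can be chosen in at most $\binom{qN^2}{d}\le n^de^{o(n)}$ ways, and the marking in $n!$ ways.

Each isomorphism class of marked, typed graphs $K$ is obtained $\prod_zN(z)!/|\mathrm{Aut}\,K|$ times, where automorphisms preserve the labels, the types and the marking. Build an automorphism outwards along a spanning forest rooted at the marked vertices. There is a choice only along edges leaving a defective vertex, so $|\mathrm{Aut}\,K|\le e^{o(n)}$ by (b). The number of isomorphism classes is therefore at most
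$$e^{o(n)}\,n!\,n^d\,\frac{\prod_zN(z)!^{2q-1}}{\prod_{t,z,z'}N_t(z,z')!}=n!\,n^{M-N}\exp\big(n\Psi_1(\gamma,D)+o(n)\big).$$
Here we used Stirling's formula in the form $\log k!=k\log n-n\varphi(k/n)+O(\log n)$ for $k=O(n)$, and the identity
$$(2q-1)\sum_zN(z)-\sum_{t,z,z'}N_t(z,z')=M-d-N.$$

It remains to recover the model from the marked, typed graph $K$. The types of the marked vertices give $\psi$. There are $e^{o(n)}$ choices for $W$, and at most $n^b$ choices for the values $\sigma(s)v$ with $v\notin W$. For $v\in W$, the marked vertex $\sigma(s)v$ is the end of a path which starts at $v$ and spells $w_s(\psi(v))$. This path is unique unless $v$ is within distance $L$ of a defective vertex. By (b), that happens for only $o(n)$ points $v$, and each of them has boundedly many such paths. So each $K$ comes from at most $n^be^{o(n)}$ models. Using (d), we get
$$|\cM_n|\le n!\,n^{(r-1)n}\exp\big(n\Psi_1(\gamma,D)+o(n)\big)=n!^r\exp\big(n(\Psi_1(\gamma,D)+r-1)+o(n)\big).$$
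Comparing with Corollary \ref{C:models} gives the second inequality in \eqref{E:goal}.
\end{proof}

\section{The pin-down argument}

We return to the setting of Section \ref{S:truncation}. Let $\beta$ be a generating partition for $\Gamma\acts X$ which has finite entropy and reads $u$. Fix $0<\varepsilon\le1/2$ and $L\ge1$, and let $\Delta\acts(Y,m)$ be the action induced by $c_L$.

\subsection{Critical sites}

We refer to the elements of $\Delta$ as \emph{sites}.

\begin{definition}
A site $h$ is \emph{critical} for $y\in Y$ if $h\cdot y\in X$. The point $y$ is \emph{present} at $h$ if $h\cdot y\in B_L\cdot X$.
\end{definition}

Every point has a critical site. By Lemma \ref{L:subtree}, the sites at which it is present form a subtree.

Let $\Pi$ be a Poisson process on $Y$ with intensity $\varepsilon m$. As $m$ is nonatomic, $\Pi$ is a random countable subset of $Y$. Let $\Pi_h$ be the set of its points which are present at $h$. Its cardinality is a Poisson variable with finite mean $\varepsilon m(B_L\cdot X)$. Given $\Pi$, choose a uniformly random linear order $\prec_h$ on each $\Pi_h$, independently for different sites.

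Let $\Omega$ be the resulting probability space of pairs $\omega=(\Pi,(\prec_h)_{h\in\Delta})$. The group $\Delta$ acts on it, preserving the probability: the configuration of $k\omega$ is $k\cdot\Pi$, and its order at the site $h$ is transported from $\prec_{hk}$. We set
$$\kappa:=\EE\log\big(|\Pi_1|!\big)<\infty.$$
This constant depends on $L$ and may be very large, but it will cancel exactly.

\subsection{Defining the partitions}

Fix a Borel linear order on $Y$ for which the atoms of $\beta$ are intervals, and call it the \emph{reference order}. We use four partitions of $\Omega$.

\begin{enumerate}
\item The partition $\beta^*$ records the numbers $|\Pi\cap P|$, for $P\in\beta$.

\item The \emph{pin-down partition} $\theta$ refines $\beta^*$ as follows. List the points of $\Pi\cap X$ in the reference order. Note that $\beta^*$ determines the value of $\beta$ on each entry of the list. For each entry $x$ and each $s\in S\cup S^{-1}$, the site $h=c_L(s,x)$ is critical for $x$, and we record the position of $h\cdot x=sx$ in the list of $(h\cdot\Pi)\cap X$.

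\item The partition $\pi$ records the permutation of $\{1,\dots,|\Pi_1|\}$ which compares $\prec_1$ with the reference order. Thus $H(\pi)<\infty$ and $H(\pi|\Pi)=\kappa$.

\item Let $E\subset\Delta$ be a finite subtree. To each $y\in\Pi$ which is present at some site of $E$ we attach a \emph{record}. It consists of the $B_LE$-name of $y$, together with the position of $y$ in $\prec_h$ for each $h\in E$ at which $y$ is present. The partition $\eta_E$ is given by the set of these records.
\end{enumerate}

\subsection{Entropy estimates}

\begin{proposition}\label{P:upper}
The partition $\theta$ has finite entropy, and for fixed $\varepsilon$,
$$\limsup_{L\to\infty}F_\Delta(\theta)\le\varepsilon F_\Lambda(\beta)-(r-1)\varphi(\varepsilon)+2r\varepsilon^2\Big(4+\log\frac1\varepsilon\Big),$$
where $F_\Lambda(\beta)$ refers to the original action $\Lambda\acts X$.
\end{proposition}

\begin{proof}
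A Poisson variable $J$ with mean $a$ has entropy $\varphi(a)+\EE\log J!$. Since $0\le\log J!\le J(J-1)$,
\begin{equation}\label{E:Poisson}
\varphi(a)\le H(J)\le\varphi(a)+a^2.
\end{equation}
The numbers of points in disjoint sets are independent. So $\beta^*$ has finite entropy, and by \eqref{E:scaling},
\begin{equation}\label{E:vertex}
H(\beta^*)\ge\varphi(\varepsilon)+\varepsilon H(\beta).
\end{equation}

Let $t\in T_0$. The partition $\beta^*\vee t^{-1}\beta^*$ is determined by the numbers of points of $\Pi$ in the level sets of the $\{1,t\}$-name within $X\cup t^{-1}\cdot X$. By Lemma \ref{L:truncation}, these level sets are
$$P\cap t^{-1}P'\cap X_t^L,\qquad P\setminus X_t^L,\qquad t^{-1}\cdot(P'\setminus X^L_{t^{-1}})\qquad(P,P'\in\beta),$$
where $t^{-1}P'$ is taken in the original action. Their total measure is at most $2$. Since $\varphi$ is increasing, the first family contributes at most $\varphi(\varepsilon)+\varepsilon H(\beta\vee t^{-1}\beta)$ to $\Phi_\varepsilon(\beta,\{1,t\})$. By Lemmas \ref{L:truncation} and \ref{L:uniform}, the contribution of the other two tends to zero as $L\to\infty$. Thus \eqref{E:Poisson} gives
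\begin{equation}\label{E:edge}
\limsup_{L\to\infty}H(\beta^*\vee t^{-1}\beta^*)\le\varphi(\varepsilon)+\varepsilon H(\beta\vee t^{-1}\beta)+4\varepsilon^2.
\end{equation}
In the second expression in \eqref{E:F}, omitting the letters $\bar s$ can only increase the value. Hence
$$F_\Delta(\beta^*)\le\sum_{t\in T_0}H(\beta^*\vee t^{-1}\beta^*)-(2r-1)H(\beta^*),$$
and \eqref{E:vertex} and \eqref{E:edge} yield
\begin{equation}\label{E:star}
\limsup_{L\to\infty}F_\Delta(\beta^*)\le\varepsilon F_\Lambda(\beta)-(r-1)\varphi(\varepsilon)+4r\varepsilon^2.
\end{equation}

Given $\beta^*$, the partition $\theta$ is a list of positive integers $i_1,\dots,i_k$ of known length $k=2r|\Pi\cap X|$, and $\EE k=2r\varepsilon$. The integer attached to $(x,s)$ exceeds $1$ by at most the number of points of $\Pi\setminus\{x\}$ in $c_L(s,x)^{-1}\cdot X$, a set of measure one. By the Mecke formula \cite[Theorem 4.1]{Last-Penrose}, $\EE\sum_l(i_l-1)\le2r\varepsilon^2$. Gibbs' inequality, applied with the product of the geometric laws $i\mapsto(1-\varepsilon)\varepsilon^{i-1}$, gives
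\begin{equation}\label{E:links}
H(\theta|\beta^*)\le2r\varepsilon\log\frac1{1-\varepsilon}+2r\varepsilon^2\log\frac1\varepsilon\le2r\varepsilon^2\Big(2+\log\frac1\varepsilon\Big).
\end{equation}
The proposition follows from \eqref{E:star}, \eqref{E:links} and Lemma \ref{L:F}(1).
\end{proof}

\begin{proposition}\label{P:pin}
The translates of $\theta$ determine $\Pi$ almost surely. Consequently, $\theta\vee\pi$ is generating for $\Delta\acts\Omega$, and
$$f(\Delta\acts\Omega)\le F_\Delta(\theta)+\kappa.$$
\end{proposition}

\begin{proof}
Suppose that $\theta(h\omega)$ is known for every $h\in\Delta$. Let $x$ be the $i$-th point of $(h\cdot\Pi)\cap X$. From $\theta(h\omega)$ we read $\beta(x)$. Since $\beta$ reads $c_L$, this gives $k=c_L(s,x)$ for every $s\in S\cup S^{-1}$. We also read the position of $sx$ in the list of $(kh\cdot\Pi)\cap X$. So we can repeat the procedure with $sx$ in place of $x$, and by induction we obtain $\beta(gx)$ for all $g\in\Gamma$.

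These values determine $x$ outside a null set, and $\Pi$ almost surely avoids all translates of that set. Thus $(h\cdot\Pi)\cap X$ is determined for every $h$. Every point has a critical site, so $\Pi$ is determined. The translates of $\pi$ then determine the orders.

By Theorem \ref{T:Bowen} and Lemma \ref{L:F}(1), for every $\rho$,
$$f(\Delta\acts\Omega)\le F_\Delta(\theta^{B_\rho}\vee\pi)\le F_\Delta(\theta)+H(\pi|\theta^{B_\rho}).$$
As $\rho\to\infty$, the last term tends to $H(\pi|\Pi)=\kappa$.
\end{proof}

\begin{proposition}\label{P:lower}
For every $L$,
$$f(\Delta\acts\Omega)\ge\varepsilon f(\Gamma\acts X)-(r-1)\varphi(\varepsilon)+\kappa.$$
\end{proposition}

\begin{proof}
By construction $h^{-1}\eta_E=\eta_{Eh}$. We claim that
\begin{equation}\label{E:join}
\eta_{E\cup E'}=\eta_E\vee\eta_{E'}\qquad\text{for finite subtrees $E,E'$ which intersect.}
\end{equation}
Clearly the left side refines the right side. Conversely, three pairwise intersecting subtrees of a tree have a common vertex. So a point which is present both in $E$ and in $E'$ is present at a site of $E\cap E'$, and its two records are matched by its position in the order at that site. Any other point in $\eta_E$ is absent from $E'$, so its $B_LE'$-name is identically $*$, and symmetrically. This proves \eqref{E:join}.

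Let $\eta:=\eta_{B_1}$. By \eqref{E:join}, $\eta^{B_{\rho-1}}=\eta_{B_\rho}$ for $\rho\geq1$. The translates of $\eta$ therefore determine the full $\Delta$-name of each point of $\Pi$, together with its positions in all the orders. By \eqref{E:returns}, and since $\beta$ reads $c_L$, the $\Delta$-name of $x\in X$ determines $(\beta(gx))_{g\in\Gamma}$. So $\Delta$-names separate the points of $Y$ outside a null set, and $\eta$ is generating.

Next we compute $H(\eta_E)$. Let $Z$ run over the level sets in the definition of $\Phi_\varepsilon(\beta,B_LE)$. Consider a possible value of $\eta_E$, in which $n_Z$ records have name $Z$ and $n_h$ records are present at $h$. Given $\Pi$ with these numbers of points, there are $\prod_{h\in E}n_h!$ equally likely systems of orders on the sites of $E$. The records are pairwise distinct, so exactly $\prod_Zn_Z!$ of these systems produce the given value. Its probability is thus
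$$\prod_Z e^{-\varepsilon m(Z)}\frac{(\varepsilon m(Z))^{n_Z}}{n_Z!}\cdot\frac{\prod_Zn_Z!}{\prod_{h\in E}n_h!}=\frac{\prod_Ze^{-\varepsilon m(Z)}(\varepsilon m(Z))^{n_Z}}{\prod_{h\in E}n_h!}.$$
Taking the expectation of minus the logarithm, we get the exact formula
\begin{equation}\label{E:exact}
H(\eta_E)=\Phi_\varepsilon(\beta,B_LE)+|E|\kappa<\infty.
\end{equation}

The sum $\sum_{t\in T}|B_\rho\cap B_\rho t|$ counts the edges of a ball in a Cayley tree, so it equals $|B_\rho|-1$. Hence
$$\sum_{t\in T}|B_\rho\cup B_\rho t|-(2q-1)|B_\rho|=1.$$
Together with \eqref{E:join} and \eqref{E:exact}, this gives
$$F_\Delta(\eta^{B_{\rho-1}})=\Psi_\varepsilon(\beta,L+\rho)+\kappa\qquad(\rho\ge1).$$
Now apply Proposition \ref{P:folding} and take the infimum over $\rho$.
\end{proof}

We can now prove the general form of our result, in which only one of the two cocycles is restricted.

\begin{theorem}\label{T:main}
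Let $\Gamma$ and $\Lambda$ be finitely generated free groups which act freely on $(X,\mu)$ with the same orbits, and let $u:\Gamma\times X\to\Lambda$ be the associated cocycle. Suppose that $u(s,\cdot)$ has finite entropy for every $s\in S$, and that $\Lambda\acts X$ has a generating partition of finite entropy. Then so does $\Gamma\acts X$, and
$$f(\Gamma\acts X)\le f(\Lambda\acts X).$$
\end{theorem}

\begin{proof}
Let $\alpha$ be the join of a finite entropy generating partition for $\Lambda$ with the partitions defined by $u(s,\cdot)$, $s\in S\cup S^{-1}$. It has finite entropy, because $u(s^{-1},x)=u(s,s^{-1}x)^{-1}$. The values $(\alpha(gx))_{g\in\Gamma}$ determine the bijection $u(\cdot,x):\Gamma\to\Lambda$, hence the values $(\alpha(hx))_{h\in\Lambda}$, hence $x$. So $\alpha$ is generating for both actions.

Let $\beta$ be any refinement of $\alpha$ with finite entropy. By Propositions \ref{P:pin} and \ref{P:lower}, for all $L$ and $\varepsilon$,
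$$\varepsilon f(\Gamma\acts X)-(r-1)\varphi(\varepsilon)\le f(\Delta\acts\Omega)-\kappa\le F_\Delta(\theta).$$
Let $L\to\infty$ and apply Proposition \ref{P:upper}. The terms $(r-1)\varphi(\varepsilon)$ cancel, and after dividing by $\varepsilon$ we are left with
$$f(\Gamma\acts X)\le F_\Lambda(\beta)+2r\varepsilon\Big(4+\log\frac1\varepsilon\Big).$$
Letting $\varepsilon\to0$ gives $f(\Gamma\acts X)\le F_\Lambda(\beta)$. Finally, take $\beta=\alpha^{B_\rho}$, with $B_\rho$ the ball in $\Lambda$, and let $\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro}]
Identify the two spaces by means of the orbit equivalence, and apply Theorem \ref{T:main} in both directions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Bernoulli}]
If the base has finite entropy, the $f$-invariant of the shift equals that entropy \cite{Bowen-f, Bowen-Markov}. If the base has infinite entropy, the shift has no generating partition of finite entropy \cite{KL11}. By Theorem \ref{T:intro}, Shannon orbit equivalent shifts therefore have the same base entropy. Shifts with the same base entropy are conjugate, by Ornstein's theorems \cite{Ornstein, Ornstein-inf} and Stepin's coinduction argument \cite{Stepin}. Lastly, a conjugacy is a Shannon orbit equivalence.
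\end{proof}

\end{document}
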